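\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}{Remark}[thm]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lb}{\underline{L}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\lra}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{First singularities and the maximal development for John's wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how solutions to John's equation $u_{tt}-\Delta u=u_t^2$ in three space dimensions blow up. We first consider small compactly supported data, with no symmetry or nondegeneracy assumption. We show that $(T-t)\norm{u_t(t)}_{L^\infty}\to1$ at the lifespan $T$. Near every first singular point, the boundary of the maximal development is a smooth spacelike hypersurface on which $u$ diverges logarithmically. This is not the singularity predicted by H\"ormander's asymptotic equation. We then consider data of arbitrary size. For all radial data, the entire boundary has the same structure, apart from the center and a possible light cone issuing from it. An explicit solution shows that this exception is necessary. In one space dimension there is no exception.
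\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the singularities of solutions to the semilinear wave equation
\begin{equation}\label{john}
u_{tt}-\Delta u=u_t^2\qquad\text{in }\R^{1+3}_{t,x}.
\end{equation}
After replacing $u$ by $-u$, this is John's equation $\Box u=u_t^2$, where $\Box=-\partial_t^2+\Delta$. It is the basic example of a wave equation that violates the null condition.

John \cite{John81} proved that no nonzero solution to \eqref{john} with $C_c^\infty$ data is global. His proof is by contradiction, and it does not tell us what the singularity looks like. Speck \cite[Section 1]{Speck20} pointed out that a sharp description of the blowup is an open problem. The problem is recalled by Yu \cite[Section 1.1]{Yu} and by Liu and Raees \cite{LR}.

We give such a description in two settings. In the first, the data are small but otherwise arbitrary, and we describe every singularity that occurs at the first blowup time. In the second, the data are radial or planar but of any size, and we describe the boundary of the maximal development at all times. In both settings the local behavior is given by the explicit solutions
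\begin{equation}\label{ua}
u^a(t,x)=-(1-|a|^2)\log(a\cdot x-t),\qquad a\in\R^3,\ |a|<1.
\end{equation}
We do not assume that the data are close to one of these solutions.

\subsection{Background}

For quasilinear equations that violate the null condition, small solutions form shocks. Alinhac \cite{Al99} described the first singularity under a nondegeneracy condition on the data. Christodoulou \cite{Chr} and Speck \cite{Speck16} worked without this condition and obtained information on the maximal development. For a recent result on the maximal development for the Euler equations, see Abbrescia, Speck, and Yu \cite{ASY}.

For power nonlinearities, Caffarelli and Friedman \cite{CF85,CF86} proved that the blowup surface is $C^1$ when the data satisfy certain sign and size conditions. Merle and Zaag \cite{MZ07,MZ12} treated arbitrary data in one space dimension, where the blowup curve can have corners. Smooth spacelike blowup surfaces and their stability were studied by Kichenassamy \cite{Kich} for exponential nonlinearities and by Kadar and Li \cite{KL} for powers.

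Less is known for derivative nonlinearities. Speck \cite{Speck20} proved stable ODE-type blowup for quasilinear variants of \eqref{john} in which the coefficient of $\Delta u$ vanishes at the singularity. In one space dimension, Sasaki \cite{Sas} proved $C^1$ regularity of the blowup curve under conditions of Caffarelli--Friedman type. Also in one dimension, Gough \cite{Gough} and Liu and Raees \cite{LR} proved that the solutions \eqref{ua} are stable, using the method of Ghoul, Liu, and Masmoudi \cite{GLM}. Liu and Raees conjectured that these solutions describe every smooth blowup solution in one dimension. Stable blowup on a sphere was obtained by del Pino, Gough, and Musso \cite{dPGM}.

\subsection{The asymptotic equation}\label{sec:asy}

Fix $(f,g)\in C_c^\infty(\R^3)^2$, not identically zero and supported in $|x|\le R$. We consider the data
\begin{equation}\label{data}
(u,u_t)|_{t=0}=(\eps f,\eps g).
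\end{equation}
Write $r=|x|$, $\omega=x/r$ and $q=r-t$. Let $u^{\rm lin}$ be the free wave with data $(f,g)$, and let
\[
F(q,\omega)=\lim_{t\to\infty}t\,u^{\rm lin}_t(t,(t+q)\omega).
\]
By \cite[Section 6.2]{Hor}, $F$ is smooth, nonzero and supported in $|q|\le R$. It is the $q$-derivative of a compactly supported function, so $F_*:=\max F>0$.

Set $L=\partial_t+\partial_r$ and $\Lb=\partial_t-\partial_r$. Define the outgoing and incoming parts of $u$ by $P=\frac12\Lb(ru)$ and $M=\frac12L(ru)$. Then \eqref{john} reads
\begin{equation}\label{PM}
LP=\Lb M=\frac{(P+M)^2}{2r}+\frac{\Delta_\omega u}{2r},\qquad P+M=ru_t.
\end{equation}
Dropping $M$ and $\Delta_\omega u$ gives H\"ormander's asymptotic equation $LP=P^2/(2t)$, with the solution
\begin{equation}\label{ric}
P=\frac{\eps F}{1-\frac12\eps F\log t}.
\end{equation}
When $F\le0$ this solution is global, and Yu \cite{Yu} used such profiles to construct global solutions whose data are not compactly supported. For the data \eqref{data}, it blows up at $\eps\log t=2/F_*$. John \cite{John87} and H\"ormander \cite[Section 6.5]{Hor} proved the corresponding lower bound for the lifespan $T$.

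Unlike in the quasilinear case, the asymptotic equation does not describe the first singularity. Let us explain this formally, ignoring powers of $\eps$. Near a nondegenerate maximum of $F$, \eqref{ric} gives $P\approx(\tau+q^2)^{-1}$, where $\tau=(T-t)/(2T)$ and $q$ is measured from the maximum. It predicts that $\max u_t\approx2/(T-t)$ and that $u$ grows like $(T-t)^{-1/2}$. However, \eqref{PM} then gives $M\approx T^{-1}\int P^2\,dq\approx T^{-1}\tau^{-3/2}$, which reaches the size of $P$ when $T-t\approx1/T$. From that time on the incoming and outgoing parts interact strongly, and their interaction has no small parameter. We will see that both predictions are false.

\subsection{The main results}

Given smooth data, let $\D$ be their maximal development. It is the largest relatively open subset of $\{t\ge0\}$ that contains the backward light cone of each of its points and carries a smooth solution. We have $\D=\{0\le t<\T(x)\}$, where either $\T\equiv\infty$ or $\T$ is positive and $1$-Lipschitz; see \cite{Al95}. The lifespan is $T=\inf\T$.

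\begin{defn}\label{def}
We say that $u$ has \emph{ODE blowup at $x_*$} if the following holds in a neighborhood of $x_*$. The function $\T$ is $C^\infty$ with $|\nabla\T|<1$, and there is a $C^\infty$ function $u_\infty(x)$ such that, uniformly as $d:=\T(x)-t\to0^+$,
\begin{align*}
u&=-(1-|\nabla\T|^2)\log d+u_\infty(x)+O(d\,|\log d|),\\
(u_t,\nabla u)&=\frac{1-|\nabla\T|^2}{d}\,(1,-\nabla\T)+O(|\log d|).
\end{align*}
\end{defn}

\begin{thm}\label{thm1}
Let $(f,g)\in C_c^\infty(\R^3)^2$ be nonzero. For all sufficiently small $\eps>0$, the solution to \eqref{john} with data \eqref{data} has the following properties.
\begin{enumerate}[\rm(i)]
\item The lifespan $T$ is finite, and $\lim_{t\to T}(T-t)\norm{u_t(t)}_{L^\infty}=1$.
\item The solution has ODE blowup at every $x_*$ with $\T(x_*)=T$. In particular, for some $\eta>0$, the graph of $\T$ is a smooth spacelike hypersurface in $\{t<T+\eta\}$, and $u\to+\infty$ on it.
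\item We have $\eps\log T\to2/F_*$ as $\eps\to0$. The points in {\rm(ii)} satisfy $||x_*|-T|\le C$ with $C$ independent of $\eps$. If $F$ attains its maximum on a finite set, then the distance from $(|x_*|-T,x_*/|x_*|)$ to that set tends to $0$ as $\eps\to0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The maximum of $F$ may be degenerate, and it may be attained on any compact set. The content of the theorem lies in (i) and (ii), which concern the first singular time itself. The limit of $\eps\log T$ is recorded only because it comes out of the proof.
\end{rmk}

\begin{rmk}
No Cauchy horizon issues from the first singularities, in contrast with shock formation. We do not claim that the first singular point is unique. Without symmetry, we also do not describe the boundary of $\D$ far from these points.
\end{rmk}

Our second result has no smallness or sign assumption.

\begin{thm}\label{thm2}
Let $u$ be a solution to \eqref{john} with smooth data, and suppose that $\T\not\equiv\infty$.
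\begin{enumerate}[\rm(i)]
\item Suppose that the data are radial, and set $r_H=\sup\{r\ge0:\T(r)=\T(0)+r\}$. Then $u$ has ODE blowup at every $x$ with $|x|>r_H$.
\item Suppose that the data depend only on $x_1$. Then $u$ has ODE blowup at every point.
\end{enumerate}
\end{thm}

\begin{rmk}
By John's theorem, part (i) applies to every nonzero radial solution with $C_c^\infty$ data. For small data we have $r_H\le|x_*|/2$, with $x_*$ as in Theorem \ref{thm1}. Indeed, $r\le r_H$ implies $T+r\le\T(r)\le T+||x_*|-r|$. In this case the boundary is described from the radius $T/2+O(1)$ out to infinity.
\end{rmk}

\begin{rmk}
Part (ii) proves the conjecture of Liu and Raees for $u_{tt}-u_{xx}=u_t^2$. It also shows that, unlike for power nonlinearities, the blowup curve has no characteristic points.
\end{rmk}

\begin{rmk}
The conclusion is stable outside of symmetry. At each point in question, the proof verifies the hypothesis of Proposition \ref{prop:stab} at some scale. This is an open condition on a compact subset of $\D$. Hence, given a compact set of such points, all data that are close enough in $C^\infty$ have ODE blowup on that set.
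\end{rmk}

We now outline the proofs. In Section \ref{sec3}, we follow the asymptotic equation up to a time $t_0$ at which $P$ is a small positive power of $t_0$. The main part of the proof of Theorem \ref{thm1} is Section \ref{sec4}, which covers the whole interval $[t_0,T)$. Set $\lambda=t_0\norm{u_t}_{L^\infty}$, and let $X$ be a spatial translation or a rotation. We must show that the angular term in \eqref{PM} stays negligible. This requires that applying $X$ to the solution costs less than a factor $\lambda$, whereas solutions to the linearized equation lose exactly this factor.

The gain comes from convexity. The function $X^2u$ solves the linearized equation with the nonnegative source $2(Xu_t)^2$. The linearization of \eqref{PM} satisfies a comparison principle, up to small errors. So we can bound $X^2u_t$ \emph{from below} with the loss of only one factor of about $\lambda$. Since $u_t$ is bounded from above, $X$ then costs only about $\lambda^{1/2}$. Energy estimates transfer this gain to all higher derivatives. The argument needs no approximate solution, which is why it passes through the interaction of Section \ref{sec:asy} and allows degenerate data.

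In Section \ref{sec5}, we prove that the solutions \eqref{ua} are stable, and that their perturbations blow up on smooth surfaces. We use $u$ itself as the time variable. Straightening the blowup surface by a change of variables is an old idea; see \cite{Al95,Kich,KL}. In Section \ref{sec6}, we let $t\to T$ and prove Theorem \ref{thm1}.

Theorem \ref{thm2} is proved in Section \ref{sec7}. The comparison of directional derivatives and the use of blowup limits there follow Caffarelli and Friedman \cite{CF85} and Sasaki \cite{Sas}. They impose monotonicity on the data. We show instead that the equation creates it near every singular point.

\subsection{An example}

The function
\[
u=-2\log\big((1-t)^2+|x|^2\big)
\]
solves \eqref{john} away from the point $(1,0)$. Indeed, both sides of \eqref{john} equal $16(1-t)^2((1-t)^2+|x|^2)^{-2}$. Multiply its data by a radial cutoff $\chi(x/A)$ with $A$ large. In the cutoff region all derivatives are $O(A^{-1}\log A)$, so the new solution stays bounded there up to time $2$. We obtain radial $C_c^\infty$ data with
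\[
T=1,\qquad (T-t)\norm{u_t(t)}_{L^\infty}\to4,\qquad \T(x)=1+|x|\quad\text{for }|x|\le1.
\]
Thus smallness cannot be removed from Theorem \ref{thm1}, and the condition $|x|>r_H$ cannot be removed from Theorem \ref{thm2}. We do not classify the singularities at the center.

\section{Preliminaries}

\subsection{Notation}

We write $v=u_t$ and $V=rv=P+M$. We use $\partial$ for spacetime derivatives and $\nabla$ for spatial ones, and $y_+=\max(y,0)$. In Sections \ref{sec3}, \ref{sec4} and \ref{sec6}, constants may depend on $(f,g)$ but not on $\eps$ unless indicated, and $o(1)$ tends to $0$ uniformly as $\eps\to0$. We write $A\sim B$ if $A\lesssim B\lesssim A$.

We use the standard local theory \cite{Hor,Sogge}: existence, uniqueness and continuous dependence in backward light cones. We also use the continuation criterion: for $C_c^\infty$ data, $T<\infty$ implies that $v$ is unbounded on $[0,T)\times\R^3$.

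For any function $\phi$, set $P_\phi=\frac12\Lb(r\phi)$ and $M_\phi=\frac12L(r\phi)$. Then
\begin{equation}\label{PMphi}
P_\phi+M_\phi=r\phi_t,\qquad LP_\phi=\Lb M_\phi=\frac r2(\phi_{tt}-\Delta\phi)+\frac{\Delta_\omega\phi}{2r}.
\end{equation}

\subsection{Commuting vector fields}

We let $Z$ range over the translations $\partial_\alpha$, the rotations $\Omega_{ij}$, the Lorentz boosts, and the scaling $S=t\partial_t+r\partial_r$. We let $X$ range over the six fields $\partial_i$ and $\Omega_{ij}$. We write $Z^I$ and $X^I$ for products of $|I|$ such fields, and $|Z^{\le k}\phi|=\sum_{|I|\le k}|Z^I\phi|$. Recall that $\Delta_\omega=\sum_{i<j}\Omega_{ij}^2$. The fields $X$ commute with $\Box$ and $\partial_t$, so
\begin{equation}\label{convex}
\phi=X^2u\quad\text{satisfies}\quad\phi_{tt}-\Delta\phi=2v\phi_t+2(Xv)^2.
\end{equation}

We recall the following estimates from \cite{Hor,Sogge}; the second is the Klainerman--Sobolev inequality:
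\begin{equation}\label{KS}
|\partial^k\phi|\lesssim\lra{t-r}^{-k}|Z^{\le k}\phi|,\qquad
\lra{t+r}\lra{t-r}^{1/2}|\phi|\lesssim\norm{Z^{\le2}\phi(t)}_{L^2}.
\end{equation}
The derivatives tangent to the outgoing cones gain a factor $\lra{t+r}^{-1}$. Thus, for $r\ge t/2\ge1$,
\begin{equation}\label{good}
|M_\phi|+|r\partial\phi-(1,-\omega)P_\phi|\lesssim|Z^{\le1}\phi|,\qquad |LM_\phi|\lesssim t^{-1}|Z^{\le2}\phi|.
\end{equation}

\subsection{Two elementary lemmas}

\begin{lem}\label{lem:landau}
Let $\psi$ be smooth on a set that is invariant under the flow of a field $X$. All norms are taken over this set.
\begin{enumerate}[\rm(a)]
\item For $k\ge2$, we have $\norm{X\psi}_{L^\infty}\le C_k\norm{\psi}_{L^\infty}^{1-1/k}\norm{X^k\psi}_{L^\infty}^{1/k}$.
\item If $|\psi|\le A$ and $X^2\psi\ge-B$ with $A,B>0$, then $|X\psi|\le2\sqrt{AB}$.
\end{enumerate}
\end{lem}
\begin{proof}
Restrict $\psi$ to an integral curve of $X$, parametrized by $\R$. Part (a) is the Landau--Kolmogorov inequality. For (b), Taylor's formula gives $h\psi'(0)\le2A+Bh^2/2$ for all $h\in\R$. Now optimize in $h$.
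\end{proof}

For a continuous function $h\ge0$ and a pair of functions of $(t,r)$, define
\[
\mcl L_h(A,B)=\big(LA-h(A+B),\ \Lb B-h(A+B)\big).
\]
Inequalities between pairs are understood componentwise.

\begin{lem}\label{lem:comp}
Let $\mcl U$ be a backward characteristic triangle or a characteristic rectangle in the $(t,r)$-plane. Suppose that $A,B$ are Lipschitz on $\mcl U$ and that $\mcl L_h(A,B)\ge0$ almost everywhere along each characteristic. If $A,B\ge0$ on the past boundary of $\mcl U$, then $A,B\ge0$ in $\mcl U$.
\end{lem}
\begin{proof}
Let $y(t)$ be the maximum of $(-A)_+$ and $(-B)_+$ at time $t$. Integrating along characteristics gives $y(t)\le2\norm h_{L^\infty}\int^ty$. Hence $y\equiv0$.
\end{proof}

\subsection{An energy estimate}

For the solution with data \eqref{data} and $t<T$, set
\[
\Lambda(t)=\norm{v(t)}_{L^\infty},\qquad\Gamma(t)=\exp\int_0^t\Lambda\,ds,\qquad\Theta(t)=1+\int_0^t\sum_X\norm{Xv(s)}_{L^\infty}\,ds.
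\]
The point of the next lemma is that the power of $\Gamma$ does not depend on $k$.

\begin{lem}\label{lem:energy}
For all $k\ge0$, $|I|\le k$ and $t<T$, we have $|X^Iu|+|\partial X^Iu|\le C_k\Gamma^2\Theta^{k+2}$.
\end{lem}
\begin{proof}
The fields $X$ are divergence free. For $\psi\in C_c^\infty$ and $m\ge1$, set $a_j=\sum_{|I|=j}\norm{X^I\psi}_{L^{2m/j}}$. Integration by parts and H\"older's inequality give $a_j^2\le C_ma_{j-1}a_{j+1}$ for $0<j<m$. This yields the Gagliardo--Nirenberg inequality $a_j\le C_ma_0^{1-j/m}a_m^{j/m}$.

Let $\mcl E_k=\sum_{|I|\le k}\norm{\partial X^Iu}_{L^2}$. The function $X^I(v^2)-2vX^Iv$ is, for $|I|\ge1$, a sum of products $X^J(Xv)\,X^{J'}(X'v)$ with $|J|+|J'|=|I|-2$. We apply the inequality above to the functions $Xv$, with $m=|I|-2$. The $L^2$ norm of each product is then at most $C_k\Theta'\mcl E_{k-1}$. The energy inequality gives
\[
\mcl E_0'\le2\Lambda\mcl E_0,\qquad\mcl E_k'\le2\Lambda\mcl E_k+C_k\Theta'\mcl E_{k-1}.
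\]
By induction, $\mcl E_k\le C_k\Gamma^2\Theta^k$. The translations are among the fields $X$, so the lemma follows from the Sobolev inequality.
\end{proof}

\section{Estimates in the asymptotic regime}\label{sec3}

In this section we follow the solution beyond the range of the usual lifespan estimates, to a time at which $P$ is already large.

\begin{prop}\label{prop3}
For $\eps\ll1$ there is a time $t_0<T$ with $\eps\log t_0=2/F_*+o(1)$ such that the following holds, where $\lambda_0=t_0\Lambda(t_0)$.
\begin{enumerate}[\rm(a)]
\item We have $t_0+\Gamma(t_0)\le\lambda_0^C$ and $\Theta(t_0)\le\lambda_0^{3/5}$. In particular, $\lambda_0\to\infty$ as $\eps\to0$.
\item We have $|Z^{\le6}u(t_0,x)|\le t_0^{-2/5}$ for all $x$.
\item For $t=t_0$, $r\ge t_0/2$ and each $X$, we have $P\ge-1$ and $P_{X^2u}\ge-C\lambda_0^2\log\lambda_0$.
\item If $P\ge1$ at a point with $t=t_0$ and $r\ge t_0/2$, then $F(q,\omega)\ge F_*-o(1)$ there.
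\end{enumerate}
\end{prop}

\subsection{Setup}

Let $E_j(t)=\norm{\partial Z^{\le j}u(t)}_{L^2}$ and $t_1=1/\eps$. The energy inequality and \eqref{KS} give $E_8'\le C(1+t)^{-1}E_8^2$. Hence $E_8\le C\eps$ on $[0,t_1]$, and the corresponding norm of $u-\eps u^{\rm lin}$ is $O(\eps^2\log t_1)$. Also, $P_{u^{\rm lin}}=F+O(1/t)$ by \cite[Section 6.2]{Hor}. Therefore
\begin{equation}\label{init}
P=\eps F+O(\eps^{3/2})\quad\text{for }t=t_1,\ r\ge t_1/2,\qquad\Gamma(t_1)+\Theta(t_1)\le C.
\end{equation}

We now work on an interval $[t_1,t^*]$ on which
\begin{equation}\label{boot1}
E_8(t)\le\eps t^{1/20}.
\end{equation}
The solution vanishes for $r\ge t+R$. By \eqref{KS} and integration in $r$,
\begin{equation}\label{weak}
|\partial Z^{\le6}u|\lesssim\eps t^{-19/20}\lra{t-r}^{-1/2},\qquad|Z^{\le6}u|\lesssim\eps t^{-9/20}.
\end{equation}
Let $\mcl W=\{t_1\le t\le t^*,\ r\ge t/2\}$. In $\mcl W$, \eqref{good} and \eqref{weak} give $|M|\lesssim\eps t^{-9/20}$ and $|P|\lesssim\eps t^{1/20}\lra{t-r}^{-1/2}$. Using \eqref{PM}, we obtain
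\begin{equation}\label{odeP}
LP=\frac{P^2}{2t}+O(\eps t^{-7/5}),\qquad v=\frac Pt+O(\eps t^{-7/5})\qquad\text{in }\mcl W.
\end{equation}
Each integral curve of $L$ enters $\mcl W$ through $t=t_1$ or through $r=t/2$, and then stays in $\mcl W$. In both cases, $P=\eps F(q,\omega)+O(\eps^{7/5})$ at the entry point.

\subsection{The Riccati equation}

By \eqref{odeP}, we have $P\ge-C\eps$ in $\mcl W$. Comparison with the Riccati equation gives
\begin{equation}\label{upper}
P\le\Big((\eps F_++C\eps^{7/5})^{-1}-\tfrac12\log t\Big)^{-1}
\end{equation}
as long as the bracket is positive. Along a curve with $F=F_*$, comparison from below gives $P\ge\eps F_*/2$, and it also gives
\begin{equation}\label{logt}
\eps\log t^*\le2/F_*+o(1).
\end{equation}

Let $\eps H(t)$ be the maximum of $P$ in $\mcl W$ at time $t$, so that $H\ge F_*/2$. Following $L$ from a maximum point, we get $(\log H)'\ge\eps H/(2t)-Ct^{-7/5}$ almost everywhere. Thus, for $t_1\le s\le t$,
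\begin{equation}\label{H}
\exp\int_s^t\frac{\eps H(\tau)}{\tau}\,d\tau\le C\,\frac{H(t)^2}{H(s)^2}.
\end{equation}
In particular $H(s)\lesssim H(t)$. By \eqref{weak} and \eqref{odeP}, we have $\Lambda\sim\eps H/t$. Hence $\Gamma\lesssim H^C$.

\subsection{Improving the energy bound}

We use a triangular scheme as in Lindblad \cite{Lin}. For $1\le j\le8$, commuting \eqref{john} with the fields $Z$ gives
\[
|\Box Z^{\le j}u|\lesssim|v|\,|\partial Z^{\le j}u|+|\partial Z^{\le\lfloor j/2\rfloor}u|\,|\partial Z^{\le j-1}u|.
\]
Let $w_j=t\norm{\partial Z^{\le j}u}_{L^\infty}$. By \eqref{good} and \eqref{weak}, $w_0\lesssim\eps H$. For $1\le j\le4$, we integrate \eqref{PMphi} along $L$ in $\mcl W$, and we use \eqref{weak} outside $\mcl W$. This gives
\[
w_j(t)\le C\eps+C\int_{t_1}^t\big(\Lambda w_j+s^{-1}w_{j-1}^2\big)\,ds.
\]
Since $\eps\log t\lesssim1$, Gronwall's inequality and induction yield $w_4\lesssim\eps H^C$. Next, $E_0'\le\Lambda E_0$ and $E_j'\le C\Lambda E_j+Ct^{-1}w_4E_{j-1}$ for $1\le j\le8$. The same argument gives
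\[
E_8\le C_1\eps H^{C_1}
\]
for some $C_1\ge1$.

Set $\delta=1/(100C_1)$. As long as $H\le t^\delta$, which is true at $t_1$, this improves \eqref{boot1}. The solution and \eqref{boot1} can therefore be continued. By \eqref{logt}, there must be a first time $t_0>t_1$ with $H(t_0)=t_0^\delta$. From now on $t^*=t_0$.

\subsection{Proof of Proposition \ref{prop3}}

Since $H(t_0)\ge\eps^{-\delta}\to\infty$, \eqref{upper} and \eqref{logt} imply $\eps\log t_0=2/F_*+o(1)$. Then \eqref{upper} gives (d), and \eqref{weak} gives (b). Moreover, $\lambda_0\sim\eps t_0^\delta$ and $\eps^{-1}\sim\log\lambda_0$. This gives the first bound in (a).

Let $\phi=X^2u$. By \eqref{PMphi}, \eqref{convex}, \eqref{good} and \eqref{weak}, we have
\[
LP_\phi\ge vP_\phi-C\eps t^{-7/5}\qquad\text{in }\mcl W.
\]
At the entry points $|P_\phi|\lesssim\eps$. By \eqref{odeP} and \eqref{H}, the integrating factor along $L$ is at most $CH(t)^2$. Hence $P_\phi\ge-C\eps H^2$, which proves (c).

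It also follows that $X^2v\ge-C\eps H^2/t$ on all of $\R^3$, where we use \eqref{weak} outside $\mcl W$. Lemma \ref{lem:landau}(b) gives $|Xv|\lesssim\eps H^{3/2}/t$. By \eqref{init} and \eqref{H},
\[
\Theta(t_0)\lesssim H(t_0)^{1/2}\log H(t_0).
\]
Since $H(t_0)\lesssim\lambda_0\log\lambda_0$, this proves the second bound in (a).\qed

\section{Continuity argument}\label{sec4}

\subsection{Setup}

For $t\ge t_0$, set
\[
\lambda(t)=t_0\Lambda(t),\qquad\mcl O=\{t_0\le t<T,\ r\ge t-t_0/2\}.
\]
Backward integral curves of $L$ and $\Lb$ stay in $\mcl O$ until they reach $t=t_0$. Our goal is the following proposition.

\begin{prop}\label{prop4}
For $\eps\ll1$, we have $T\le\frac{11}{10}t_0$. On $[t_0,T)$ we have $\Lambda=\max_xv$, $\Lambda'\ge\frac25\Lambda^2$ almost everywhere, and
\begin{equation}\label{high}
|X^Iv|\le C_I\Lambda\lambda^{7|I|/10}\qquad\text{for all }I.
\end{equation}
Outside $\mcl O$ we have $|v|\le1/t_0$. In $\mcl O$ we have
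\begin{equation}\label{1d}
LP=\Lb M=\frac{V^2}{2r}+O(\Lambda\lambda^{2/5}).
\end{equation}
\end{prop}

We first dispose of the interior. By Proposition \ref{prop3}(b) and \eqref{KS}, the solution $u(t_0+t_0s,t_0y)$ has data of size $O(t_0^{-2/5})$ in $C^6\times C^5$ on $|y|\le3/4$. The local theory then gives
\begin{equation}\label{interior}
|X^Iv|\le1/t_0\qquad\text{outside }\mcl O,\quad\text{for }|I|\le2\text{ and }t_0\le t\le\tfrac{11}{10}t_0.
\end{equation}
Next, Proposition \ref{prop3}(b) and \eqref{good} give
\begin{equation}\label{initM}
|M|+|M_{X^2u}|+t_0|LM|\le1\qquad\text{for }t=t_0,\ r\ge t_0/2.
\end{equation}

Let $t^*<T$ and $t^*\le\frac{11}{10}t_0$. We assume that on $[t_0,t^*]$,
\begin{equation}\label{boot2}
\lambda\ge\tfrac12\lambda_0,\qquad\Theta\le\lambda^{2/3},\qquad v\ge-\tfrac12\Lambda\ \text{ and }\ Lv\ge\tfrac12v^2-\tfrac1{10}\Lambda^2\ \text{ in }\mcl O.
\end{equation}
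Since $rLv=LP+LM-v$, these bounds hold with room at $t_0$ by \eqref{PM}, \eqref{initM} and Proposition \ref{prop3}. We will improve each of them. Note that $t_0/2\le r\le2t_0$ on the support of $u$ in $\mcl O$.

By \eqref{interior} and \eqref{boot2}, the maximum of $|v|$ is attained in $\mcl O$, at a point where $v=\Lambda$. The function $\Lambda$ is locally Lipschitz. Following $L$ from the maximum point gives $\Lambda'\ge\frac25\Lambda^2$ almost everywhere. Therefore $\lambda$ is increasing, $t^*-t_0\le3t_0/\lambda_0$, and
\begin{equation}\label{int}
\int_{t_0}^t\Lambda\,ds\le3\log\lambda(t),\qquad\int_{t_0}^t\Lambda\lambda^p\,ds\le\frac3p\lambda(t)^p\quad\text{for }p>0.
\end{equation}
Together with Proposition \ref{prop3}(a), this gives $t_0+\Gamma\le\lambda^C$.

\subsection{Higher derivatives}

By Lemma \ref{lem:energy} and \eqref{boot2},
\begin{equation}\label{crude}
|X^Iu|+|\partial X^Iu|\le C_I\lambda^{C+2|I|/3},
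\end{equation}
where the constant $C$ in the exponent does not depend on $I$.

We use this as follows. Suppose that $|\psi|\lesssim A$ with $A\ge\lambda^{-C}$, and that $|X^k\psi|\le C_k\lambda^{C+2k/3}$ for all $k$. Lemma \ref{lem:landau}(a) gives $|X\psi|\le C_kA\lambda^{2/3+2C/k}$. Taking $k$ large, we get
\begin{equation}\label{interp}
|X\psi|\lesssim A\lambda^{7/10}.
\end{equation}
Starting from $\psi=v$ and $A=\Lambda\ge\lambda^{-C}$, and iterating, we obtain \eqref{high}. Integrating in time and using Proposition \ref{prop3}(b), we also get
\begin{equation}\label{highu}
|X^Iu|\lesssim\lambda^{7|I|/10}\qquad\text{for }1\le|I|\le4.
\end{equation}
Now \eqref{1d} follows from \eqref{PM}, since $\lambda^{7/5}/t_0=\Lambda\lambda^{2/5}$.

Integrating \eqref{1d} along the characteristics gives $P,M\ge-C\lambda^{2/5}$ in $\mcl O$. Since $P+M\le2\lambda$, we conclude that
\begin{equation}\label{sign}
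v\ge-C\Lambda\lambda^{-3/5},\qquad|P|+|M|\lesssim\lambda,\qquad|\Delta_\omega M|\lesssim\lambda^{12/5}\qquad\text{in }\mcl O.
\end{equation}
For the last bound we applied \eqref{interp} twice to $M$. This is allowed because rotations preserve $\mcl O$ and $\Omega_{ij}^kM=M_{\Omega_{ij}^ku}$.

\subsection{The outgoing derivatives}

In $\mcl O$, set $A=t_0LP$, $B=t_0LM$ and $y=v/\Lambda\le1$. By \eqref{1d},
\begin{equation}\label{A}
A=\frac r{2t_0}y^2\lambda^2+O(\lambda^{7/5}),\qquad\text{where }\frac14\le\frac r{2t_0}\le1\text{ if }y\ne0.
\end{equation}
We apply $L$ to \eqref{PM} and use \eqref{highu} and \eqref{sign}. This gives
\begin{equation}\label{AB}
LA=\Lb B=v(A+B)-\frac{t_0v^2}2+\frac{t_0(\Delta_\omega M-\Delta_\omega u)}{r^2}=v(A+B)+O(\Lambda\lambda^{7/5}).
\end{equation}

\begin{lem}\label{lem:B}
In $\mcl O$, we have $-\lambda^{3/2}\le B\le C\lambda^2\log\lambda$ and
\begin{equation}\label{rate}
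Lv\ge\tfrac12v^2-C\Lambda^2\lambda^{-1/2},\qquad\lambda'\ge(\tfrac12-C\lambda^{-1/2})\Lambda\lambda.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{sign}, \eqref{A}, \eqref{AB} and $\lambda'\ge\frac25\Lambda\lambda$,
\[
(\Lb-v)(B+\lambda^{3/2})\ge\Lambda\Big[\big(\tfrac35-y\big)\lambda^{3/2}+\tfrac14y_+^3\lambda^2-C\lambda^{7/5}\Big].
\]
The right side is positive. For $y\le1/2$ this is due to the first term, and for $y\ge1/2$ it is due to the second. By \eqref{initM}, we get $B\ge-\lambda^{3/2}$. The identity $rLv=(A+B)/t_0-v$ now gives the first bound in \eqref{rate}. The second follows by evaluating at a maximum point of $v$.

Since $\int\Lambda\lambda^{-1/2}\lesssim\lambda_0^{-1/2}$, \eqref{rate} implies
\[
\exp\int_s^t\Lambda\le C\lambda(t)^2/\lambda(s)^2.
\]
Finally, $\Lb B\le vB+C\Lambda\lambda^2$. Integrating gives $B\lesssim\lambda^2(1+\int_{t_0}^t\Lambda)\lesssim\lambda^2\log\lambda$.
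\end{proof}

\subsection{A supersolution}

The pair $(A,B)$ almost solves the linearized system, but it is small where $v$ is small. We modify it to obtain a strict supersolution that is large everywhere. Set $K=10^4$ and
\[
\bar P=K\lambda^{1/10}A+\tfrac1{40}\lambda^{21/10},\qquad\bar M=K\lambda^{1/10}B+\lambda^{21/10}.
\]

\begin{lem}\label{lem:super}
In $\mcl O$, we have $c\lambda^{21/10}\le\bar P,\bar M\le C\lambda^{21/10}\log\lambda$ for some $c>0$. Both components of $\mcl L_{v_+}(\bar P,\bar M)$ are at least $\frac1{200}\Lambda\lambda^{21/10}$.
\end{lem}
\begin{proof}
The bounds on $\bar P$ and $\bar M$ follow from \eqref{A} and Lemma \ref{lem:B}. By \eqref{sign} and \eqref{AB}, we have $\mcl L_{v_+}(A,B)=O(\Lambda\lambda^{7/5}\log\lambda)$. Let $\nu=\lambda'/(\Lambda\lambda)$, so that $\nu\ge\frac12-o(1)$ by \eqref{rate}. After division by $\Lambda\lambda^{21/10}$, the two components of $\mcl L_{v_+}(\bar P,\bar M)$ are
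\[
\nu\Big(\frac{KA}{10\lambda^2}+\frac{21}{400}\Big)-\frac{41}{40}y_++o(1),\qquad
\nu\Big(\frac{KB}{10\lambda^2}+\frac{21}{10}\Big)-\frac{41}{40}y_++o(1).
\]
By \eqref{A} and $\nu\ge\frac25$, the first is at least
\[
100y^2+\tfrac1{50}-2y_+-o(1)\ge\tfrac1{100}-o(1).
\]
By Lemma \ref{lem:B} and $y\le1$, the second is at least $\frac{21}{20}-\frac{41}{40}-o(1)$.
\end{proof}

\subsection{Closing the argument}

Let $\phi=X^2u$. By \eqref{high} and \eqref{highu}, we have $|P_\phi+M_\phi|\lesssim\lambda^{12/5}$ and $r^{-1}|\Delta_\omega\phi|\lesssim\Lambda\lambda^{9/5}$. We drop the nonnegative source in \eqref{convex}, and we use \eqref{sign} to replace $v$ by $v_+$. Then \eqref{PMphi} gives
\[
\mcl L_{v_+}(P_\phi,M_\phi)\ge-C\Lambda\lambda^{9/5}\,(1,1).
\]
By Lemma \ref{lem:super}, $\mcl L_{v_+}(P_\phi+\bar P,M_\phi+\bar M)\ge0$. At $t=t_0$ this pair is nonnegative, by Proposition \ref{prop3}(c) and \eqref{initM}. We apply Lemma \ref{lem:comp} for each fixed $\omega$ and find that the pair is nonnegative in $\mcl O$. Adding its components and using \eqref{interior}, we obtain
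\[
X^2v\ge-C\Lambda\lambda^{11/10}\log\lambda\qquad\text{on all of }\R^3.
\]
Lemma \ref{lem:landau}(b) gives $|Xv|\lesssim\Lambda\lambda^{3/5}$. Hence
\[
\Theta\le\lambda_0^{3/5}+C\lambda^{3/5}\le\tfrac12\lambda^{2/3}.
\]
The other bounds in \eqref{boot2} are improved by $\lambda\ge\lambda_0$, \eqref{sign} and \eqref{rate}. The condition $t^*\le\frac{11}{10}t_0$ is improved by $t^*-t_0\le3t_0/\lambda_0$. So all the estimates hold on $[t_0,T)$, and Proposition \ref{prop4} follows.\qed

\section{Stability of the model solutions}\label{sec5}

This section is independent of the previous two. Constants may depend on $a$.

\begin{prop}\label{prop:stab}
Let $|a|<1$, and set $R_a=4+4/(1-|a|)$ and
\[
\mcl K=\{|x|\le R_a,\ \tfrac12\le a\cdot x-t\le2\}.
\]
There exist $k$ and $\eta>0$ with the following property. Let $u$ be a smooth solution to \eqref{john}, with data at some earlier time, whose maximal development contains $\mcl K$. If $\norm{u-u^a}_{C^{k+1}(\mcl K)}\le\eta$, then $u$ has ODE blowup at every $x$ with $|x|<1$.
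\end{prop}

\subsection{A change of variables}

Where $u_t>0$, we take $s=u$ as the time variable and write $t=\Phi(s,x)$. Set $n=\log\Phi_s$, $\xi=\nabla\Phi$ and $c(\xi)=(1-|\xi|^2)^{-1}$. Then $\xi_s=e^n\nabla n$, and the chain rule gives
\begin{gather*}
u_t=e^{-n},\qquad\nabla u=-e^{-n}\xi,\qquad u_{tt}=-e^{-2n}n_s,\\
\Delta u=e^{-n}(2\xi\cdot\nabla n-\dv\xi)-e^{-2n}|\xi|^2n_s.
\end{gather*}
Thus, for $|\xi|<1$, \eqref{john} becomes
\begin{equation}\label{hodo}
n_s+c(\xi)e^n(2\xi\cdot\nabla n-\dv\xi)=-c(\xi),\qquad\xi_s-e^n\nabla n=0.
\end{equation}
This system is symmetric hyperbolic once the first equation is divided by $c(\xi)$. The solution $u^a$ corresponds to $\xi=a$ and $n=\log c(a)-c(a)s$, so the characteristic speeds decay exponentially. We write
\[
z=n+c(a)s-\log c(a),\qquad\zeta=\xi-a,\qquad w=(z,\zeta).
\]

Under the hypothesis, the level set $\{u=0\}$ in $\mcl K$ is a graph $t=\Phi_0(x)$ close to $t=a\cdot x-1$. We multiply $\Phi_0-(a\cdot x-1)$ and $z(0,\cdot)$ by a cutoff that equals $1$ on $|x|\le R_a/2$, and we set $\xi(0)=\nabla\Phi_0$. This gives $C_c^\infty$ data with $\norm{w(0)}_{H^k}\lesssim\eta$. The corresponding smooth solution to \eqref{hodo} continues as long as its $C^1$ norm is bounded and $|\xi|$ stays away from $1$; see \cite[Chapter 2]{Majda}.

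\subsection{Global existence in $s$}

Fix $\delta=(1-|a|)/4$, and assume on an interval that
\begin{equation}\label{boot3}
\norm\zeta_{C^1}\le\delta,\qquad\norm z_{C^1}\le\delta(1+s).
\end{equation}
Since $c(a)\ge1$, we have $e^n\lesssim e^{-3s/4}$. For $j\ge0$, define
\[
\mcl H_j^2=\sum_{|\alpha|\le j}\int\Big(c(\xi)^{-1}|\nabla^\alpha z|^2+|\nabla^\alpha\zeta|^2\Big)\,dx\sim\norm w_{H^j}^2.
\]
We apply $\nabla^\alpha$ to \eqref{hodo} and carry out the energy estimate.

The commutators, the terms from integration by parts, and the $s$-derivative of $c(\xi)^{-1}$ all contain the factor $e^n$. By the Moser inequalities and \eqref{boot3}, their contribution to $\mcl H_j'$ is at most
\[
C_j(1+s)^{j+1}e^{-3s/4}\mcl H_j\le C_je^{-s/2}\mcl H_j.
\]
It remains to consider the source $c(a)-c(\xi)$ in the equation for $z$. It is $O(|\zeta|)$. For $1\le|\alpha|\le j$, the function $\nabla^\alpha(c(\xi))-c'(\xi)\nabla^\alpha\zeta$ consists of products with at least two differentiated factors of $\zeta$. By the Gagliardo--Nirenberg inequality for $\nabla\zeta$, its $L^2$ norm is at most $C_j\mcl H_{j-1}$. Therefore
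\[
\mcl H_j'\le(C_*+C_je^{-s/2})\mcl H_j+C_j\mcl H_{j-1},
\]
where $\mcl H_{-1}=0$ and $C_*$ does not depend on $j$. By induction,
\begin{equation}\label{Hj}
\mcl H_j(s)\le C_j\mcl H_j(0)e^{(C_*+1)s}.
\end{equation}

Choose $k$ so that $\theta=2/(k-2)$ satisfies $\theta(C_*+1)\le1/10$. By interpolation,
\[
\norm w_{C^2}\lesssim\norm w_{L^\infty}^{1-\theta}\mcl H_k^\theta\lesssim\eta^\theta e^{s/8}.
\]
The equations \eqref{hodo} now give $\norm{\zeta_s}_{C^1}\lesssim\eta^\theta e^{-s/2}$. Hence $\norm\zeta_{C^1}\lesssim\eta^\theta$, and then $\norm{z_s}_{C^1}\lesssim\eta^\theta$. For small $\eta$ this improves \eqref{boot3}. So the solution exists for all $s\ge0$.

\subsection{Asymptotics}

We interpolate again, now using \eqref{Hj} for large $j$. This gives $\norm w_{C^j}\le C_{j,\gamma}e^{\gamma s}$ for every $j$ and every $\gamma>0$. By \eqref{hodo},
\[
\norm{\xi_s}_{C^j}+\norm{n_s+c(\xi)}_{C^j}\le C_je^{-s/2}.
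\]
Hence $\xi\to\xi_\infty$ and $n+c_\infty s\to n_\infty$ in every $C^j$, where $c_\infty=c(\xi_\infty)$. In particular, $e^n\sim e^{-c_\infty s}$ and $|\nabla n|\lesssim1+s$. We insert these bounds in \eqref{hodo} and integrate from $s$ to $\infty$. This gives
\begin{equation}\label{asym}
|\xi-\xi_\infty|+|n+c_\infty s-n_\infty|\lesssim(1+s)e^n.
\end{equation}

Set $\Phi=\Phi_0+\int_0^se^n$ and $\tilde\T=\lim_{s\to\infty}\Phi$. Then $\nabla\Phi=\xi$. So $\tilde\T$ is smooth, $\nabla\tilde\T=\xi_\infty$ and $|\nabla\tilde\T|<1$. Inverting $t=\Phi(s,x)$, we obtain a solution $\tilde u$ to \eqref{john} on $\{\Phi_0\le t<\tilde\T\}$. By \eqref{asym},
\[
\tilde\T-t=\int_s^\infty e^n=c_\infty^{-1}e^n\big(1+O((1+s)e^n)\big).
\]
Combining this with \eqref{asym}, we get the expansions in Definition \ref{def} for $\tilde u$, with $u_\infty=(n_\infty-\log c_\infty)/c_\infty$.

Finally, let $|x|<2$ and $\Phi_0(x)\le t<\tilde\T(x)$. For small $\eta$, the backward light cone of $(t,x)$ meets the spacelike graph of $\Phi_0$ only over $|x|\le R_a/2$. There $\tilde u$ and $u$ have the same Cauchy data. By uniqueness and maximality, $u=\tilde u$ at all such points. Since $\tilde u\to\infty$ on the graph of $\tilde\T$, we have $\T=\tilde\T$ for $|x|<2$. This proves Proposition \ref{prop:stab}.\qed

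\section{Limit as $t\to T$}\label{sec6}

We now prove Theorem \ref{thm1}. By Propositions \ref{prop3} and \ref{prop4}, $T$ is finite and $\eps\log T\to2/F_*$. The function $\Lambda$ is increasing on $[t_0,T)$, and it tends to $\infty$ by the continuation criterion.

\subsection{The rate and the profile}

In this subsection $\eps$ is fixed, and constants may depend on it. By \eqref{high} and \eqref{int},
\begin{equation}\label{sub}
|\nabla^jv|\lesssim_j\Lambda^{1+7j/10},\qquad|\nabla^ju|\lesssim_j\Lambda^{7j/10}\qquad\text{for }j\ge1.
\end{equation}
In particular, $v_t=v^2+O(\Lambda^{7/5})$. Since $\Lambda=\max v$, we get $\Lambda'=\Lambda^2+O(\Lambda^{7/5})$ almost everywhere. Thus $(T-t)\Lambda\to1$, which is part (i).

Let $\T(x_*)=T$. For small $\ell>0$, consider the rescaled solutions
\[
u_\ell(t,x)=u(T+\ell t,x_*+\ell x)-u(T-\ell,x_*),
\]
and set $b_\ell=\ell v(T-\ell,x_*)$. Then $\limsup|b_\ell|\le1$ as $\ell\to0$. By \eqref{sub}, the data of $u_\ell$ at $t=-1$ differ from $(0,b_\ell)$ by $O(\ell^{3/10})$, in $C^j$ on each compact set and for every $j$.

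Suppose that $b_\ell\to b<1$ along a sequence. The solution with data $(0,b)$ is $-\log(1-b(t+1))$, which is smooth beyond $t=0$. By continuous dependence, $(T,x_*)\in\D$, a contradiction. Hence $b_\ell\to1$, and
\begin{equation}\label{conv}
u_\ell\to-\log(-t)\qquad\text{in }C^\infty_{\rm loc}(\{t<0\}).
\end{equation}
Proposition \ref{prop:stab} with $a=0$ shows that $u$ has ODE blowup at $x_*$. Since $\T(x)\ge|x|-R$, the sets $\{\T\le T+\eta\}$ are compact, and they decrease to $\{\T=T\}$ as $\eta\to0$. This completes part (ii).

\subsection{The location}

Constants are again independent of $\eps$. Write $x_*=(T+q_*)\omega$, and work in the $(t,r)$-plane of this $\omega$. By \eqref{conv} and \eqref{interior}, the triangle
\[
\triangle=\{t_0\le t<T,\ q_*\le r-t\le q_*+2(T-t)\}
\]
lies in $\mcl O$. Let $\mcl A$ be the open set of all $q>-t_0/2$ with $P(t_0,(t_0+q)\omega)>1$. We claim that, for a large constant $K$,
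\begin{equation}\label{loc}
\mcl A\ne\emptyset\qquad\text{and}\qquad\dist(q_*,\mcl A)\le K|\mcl A|.
\end{equation}

Suppose not; in particular $q_*\notin\mcl A$. Let $y(t)$ be the smallest number such that, on $\triangle$ up to time $t$, we have $|M|\le y(t)\lambda$ everywhere and $|P|\le y(t)\lambda$ where $r-t\notin\mcl A$. Then $y$ is continuous and $y(t_0)=o(1)$. We integrate \eqref{1d} along the characteristics.

By \eqref{int}, the points with $r-t\notin\mcl A$ contribute at most $(Cy^2+o(1))\lambda$. The other points enter only the estimate for $M$. An integral curve of $\Lb$ spends a time at most $|\mcl A|/2$ among them. At each such point $2(T-t)\ge K|\mcl A|$, so
\[
\Lambda\le\frac5{2(T-t)}\le\frac5{K|\mcl A|}.
\]
Since $V^2/r\lesssim\Lambda\lambda$, these points contribute at most $C\lambda/K$. Altogether, $y\le o(1)+C/K+Cy^2$. For large $K$, continuity gives $y\le1/10$ on $[t_0,T)$. Then $|v|\le\frac25\Lambda$ on the ray $r-t=q_*$, which contradicts \eqref{conv}. This proves \eqref{loc}.

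By Proposition \ref{prop3}(d), $\mcl A\subset\{q:F(q,\omega)\ge F_*-o(1)\}\subset[-R,R]$. So \eqref{loc} gives $|q_*|\le C$. If the maximum set of $F$ is finite, then $\mcl A\times\{\omega\}$ lies in an $o(1)$-neighborhood of it. In that case $|\mcl A|=o(1)$, and \eqref{loc} gives the last claim of part (iii).\qed

\section{Solutions of arbitrary size}\label{sec7}

In this section we prove Theorem \ref{thm2}. Constants may depend on the solution and on the point under study. We give the proof for radial solutions, and we indicate the changes for planar solutions at the end.

\subsection{Setup}

For a radial solution, \eqref{PM} is the closed system
\begin{equation}\label{rad}
LP=\Lb M=\frac{V^2}{2r},\qquad V=P+M.
\end{equation}
Write $W=(P,M)$ and $\mathbf 1=(1,1)$. Define $\mcl L=\mcl L_v$ by the formula preceding Lemma \ref{lem:comp}. Differentiating \eqref{rad} gives
\begin{equation}\label{lin}
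\mcl L(W_t)=\mcl L(SW)=0,\qquad\mcl L(\Lb W)=-\mcl L(LW)=\frac{v^2}2\mathbf 1,\qquad\mcl LW=-\frac{rv^2}2\mathbf 1.
\end{equation}

We use the following continuation principle.
\begin{enumerate}[(G)]
\item Let $\mcl Q\subset\{r>0\}$ be a closed characteristic rectangle whose two past sides lie in $\D$. If $V$ is bounded on $\mcl Q\cap\D$, then the interior of $\mcl Q$ lies in $\D$.
\end{enumerate}
Indeed, a bound for $V$ gives a bound for $W$. Picard iteration along the characteristics solves \eqref{rad} on time steps that depend only on this bound, and the derivatives satisfy linear equations.

We call a boundary point $z_*=(t_*,r_*)$ of $\D$ \emph{exposed} if $\T(r)>t_*-|r-r_*|$ for all $r\ne r_*$ near $r_*$.

\begin{prop}\label{prop7}
If $z_*$ is exposed and $r_*>0$, then $u$ has ODE blowup at each $x$ with $|x|=r_*$.
\end{prop}

Let us first deduce Theorem \ref{thm2}(i). Suppose that the boundary point over some $r>r_H$ is not exposed. Since $\T$ is $1$-Lipschitz, this point is the future endpoint of a null segment in the graph of $\T$. Extend the segment as far as possible to the past. It ends because $\T>0$, and it does not end at the center because $r>r_H$. Its past endpoint is exposed, and $\T$ has slope $\pm1$ on one side of it. This contradicts Proposition \ref{prop7}. So every boundary point with $r>r_H$ is exposed, and the theorem follows.

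We now fix an exposed point $z_*$ with $r_*>0$. Let $(\alpha,\beta)$ be null coordinates centered at $z_*$, with $\partial_\alpha=\Lb$ and $\partial_\beta=L$. For each small $\delta$ there is $\delta'\in(0,\delta)$ such that the past sides of $[-\delta,\delta']^2$ lie in $\D$. We call such a square \emph{admissible}. We work inside a fixed admissible square on which $r_*/2\le r\le2r_*$. By \eqref{rad}, $P$ increases with $\beta$ and $M$ increases with $\alpha$. Hence $P,M\ge-C_0$ there, for some $C_0>0$.

\subsection{Both components blow up}

\begin{lem}\label{lem:both}
We have $M(\alpha,0)\to\infty$ as $\alpha\to0^-$, and $P(0,\beta)\to\infty$ as $\beta\to0^-$.
\end{lem}
\begin{proof}
The two proofs are the same, so we give the first. Suppose that $|M(\cdot,0)|\le K$. By \eqref{rad}, $V(\cdot,0)\in L^2$, and hence $P(\cdot,0)\in L^2$.

For $\beta\le0$ we have $-C_0\le P(\alpha,\beta)\le P(\alpha,0)$. Thus
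\[
0\le\partial_\alpha M\le C\big(M^2+1+P(\alpha,0)^2\big).
\]
Choose $\delta$ small, and then choose $\delta_1$ so that $|M(-\delta,\beta)|\le K+1$ for $-\delta_1\le\beta\le0$. It follows that $|M|\le K+2$ on $\mcl Q'=[-\delta,0)\times[-\delta_1,0]$.

Let $Y=P+C_0+1\ge1$. On $\mcl Q'$ we have $V=Y+O(1)$. So \eqref{rad} and \eqref{lin} give
\[
\partial_\beta\log Y=\frac v2+O(1),\qquad\partial_\beta(Y_\alpha)=vY_\alpha+O(Y^3).
\]
Therefore $\partial_\beta(Y^{-2}Y_\alpha)=O(Y^{-2}|Y_\alpha|+Y)$ and $\int Y\,d\beta\lesssim1+\log Y$. Integrating from $\beta=-\delta_1$, we get
\[
|Y_\alpha|\lesssim Y^2(1+\log Y)\lesssim Y^{5/2}.
\]
Thus $Y(\cdot,0)^{-3/2}$ is Lipschitz. If its limit at $0$ were zero, we would have $Y(\alpha,0)\gtrsim|\alpha|^{-2/3}$, which is not in $L^2$. Hence $P(\cdot,0)$ is bounded, and $W$ is bounded on $\mcl Q'$.

By continuity, there are arbitrarily small admissible squares $\mcl Q$ on whose past sides $|W|$ is bounded by one fixed constant. If $\mcl Q$ is small enough, \eqref{rad} shows that $W$ is bounded on $\mcl Q\cap\D$. By (G), $z_*\in\D$, a contradiction.
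\end{proof}

\subsection{Monotonicity}

\begin{lem}\label{lem:mono}
There is an admissible square $\mcl Q$ such that, on $\mcl R=\mcl Q\cap\D$, we have $P,M\ge1$ and
\begin{equation}\label{four}
LP\sim\Lb P\sim LM\sim\Lb M\sim V^2.
\end{equation}
\end{lem}
\begin{proof}
Set $\kappa=4/r_*$, so that $2\le\kappa r\le8$, and let $y=LM-\kappa M$. Wherever $M\ge C_0+20$, we have $V\ge20$. There \eqref{rad} and \eqref{lin} give
\begin{equation}\label{yeq}
\Lb y=vy+\kappa vM+\frac{v^2}2(V-1-\kappa r)\ge vy+\frac{rv^3}4.
\end{equation}
By Lemma \ref{lem:both}, this applies on the ray $\beta=0$ from some $\alpha_1<0$ on.

On this ray, set $E=\exp\int_{\alpha_1}^\alpha v$. We have $\partial_\alpha M=vV/2\ge v(M-C_0)/2$, and hence $V\ge M-C_0\gtrsim E^{1/2}$. Since $v\gtrsim1$, \eqref{yeq} gives
\[
\partial_\alpha(y/E)\gtrsim v^3/E\gtrsim v+v^2/E.
\]
If $E$ is unbounded, then $\int v\,d\alpha=\infty$. If $E$ is bounded, we use $\int v^2\,d\alpha=\infty$, which holds because $M\to\infty$. In both cases $y>0$ at some point $(\alpha_2,0)$.

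By continuity, $y>0$ and $M>C_0+20$ at $(\alpha_2,\beta)$ for all small $\beta$. Both inequalities persist as $\alpha$ increases, by \eqref{yeq}. So they hold at all points of $\D$ near $z_*$. The same argument applies to $\Lb P$ along the ray $\alpha=0$, because $L(\Lb P)=v\Lb P+\frac12v^2(V+1)$. It shows that $\Lb P>0$ and $P>C_0+20$ near $z_*$. There we also have $LP=V^2/(2r)>\kappa P$.

Choose an admissible square $\mcl Q$ in this neighborhood. The pairs $LW-\kappa W$ and $\Lb W$ are positive on its past sides, which are compact. So there is $c\in(0,1)$ such that
\[
LW-\kappa W-c\,\Lb W\ge0,\qquad\Lb W-c\,LW\ge0
\]
on these sides. By \eqref{lin}, applying $\mcl L$ to the two pairs gives $\frac12v^2(\kappa r-1-c)\mathbf 1$ and $\frac12v^2(1+c)\mathbf 1$, which are nonnegative. By Lemma \ref{lem:comp}, both inequalities hold in $\mcl R$. Since $LP=\Lb M\sim V^2$, \eqref{four} follows.
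\end{proof}

\begin{lem}\label{lem:scale}
Near $z_*$, the function $\T$ has Lipschitz constant less than $1$, and $V\sim(\T(r)-t)^{-1}$. Moreover, $|\partial^kW|\le C_kV^{k+1}$ on $\mcl R$ for all $k$.
\end{lem}
\begin{proof}
By \eqref{four}, $-L(1/V)\sim-\Lb(1/V)\sim1$ on $\mcl R$. Any two points of $\mcl R$ can be joined in $\mcl R$ by two null segments through their common past. So $1/V$ is Lipschitz and extends to the closure of $\mcl R$.

Suppose that this extension is positive at a boundary point $z$ of $\D$ in the interior of $\mcl Q$. By monotonicity and Lipschitz continuity, $V$ is bounded on the part of $\mcl R$ in the past of a point slightly later than $z$. This contradicts (G). So $1/V$ vanishes on the graph of $\T$, and the first two claims follow.

The last claim holds for $k\le1$. If it holds up to $k-1$ with $k\ge2$, then differentiating \eqref{rad} gives $\mcl L(\partial^kW)=O(V^{k+2})$. On the other hand, \eqref{lin} and \eqref{four} give
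\[
\mcl L(V^{k-1}W_t)=(k-1)V^{k-2}\big(P_t\,LV,\ M_t\,\Lb V\big)\gtrsim V^{k+2}\mathbf 1.
\]
We apply Lemma \ref{lem:comp} to $C_kV^{k-1}W_t\pm\partial^kW$ with $C_k$ large. This proves the claim for $k$.
\end{proof}

\subsection{The blowup limit}

Set $\rho_1=SP/P_t$ and $\rho_2=SM/M_t$. These functions are bounded on $\mcl R$, and by \eqref{lin},
\begin{equation}\label{ratio}
L\rho_1=v\frac{M_t}{P_t}(\rho_2-\rho_1),\qquad\Lb\rho_2=v\frac{P_t}{M_t}(\rho_1-\rho_2).
\end{equation}
Let $\rho^+$ be the upper limit of $\max(\rho_1,\rho_2)$ as $z\to z_*$ in $\D$. Let $\rho^-$ be the lower limit of $\min(\rho_1,\rho_2)$.

Apply Lemma \ref{lem:comp} to $\gamma W_t-SW$, for constants $\gamma$, on backward triangles whose vertices tend to $z_*$. We find that for each small $\ell$, the maximum of $\rho_1$ and $\rho_2$ on the segment $\{t=t_*-\ell,\ |r-r_*|\le\ell\}$ is at least $\rho^+$. Likewise,their minimum on this segment is at most $\rho^-$.

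By Lemma \ref{lem:scale}, along a sequence $\ell\to0$ we have
\[
\ell^{-1}\big(\T(r_*+\ell x)-t_*\big)\to\T_\infty(x),\qquad\frac\ell{r_*}W(t_*+\ell t,r_*+\ell x)\to(p,m)(t,x).
\]
The first limit is locally uniform on $\R$, and $\T_\infty$ has Lipschitz constant less than $1$. The second limit is in $C^\infty_{\rm loc}(\{t<\T_\infty\})$. Writing $\bar v=p+m$, we have
\[
Lp=\Lb m=\tfrac12\bar v^2,\qquad p,m\ge0,\qquad p_t\sim m_t\sim\bar v^2,\qquad\bar v\sim(\T_\infty-t)^{-1}.
\]
The ratios converge to $t_*+r_*p_x/p_t$ and $t_*+r_*m_x/m_t$. These limits satisfy \eqref{ratio} with positive coefficients and take values in $[\rho^-,\rho^+]$. Each of the values $\rho^\pm$ is attained by one of them on $\{t=-1,\ |x|\le1\}$.

If one ratio equals $\rho^+$ at a point, then by \eqref{ratio} both equal $\rho^+$ on its backward characteristic. Applying this again, both equal $\rho^+$ in the whole backward cone of the point. The same is true for $\rho^-$. Any two backward cones intersect, so $\rho^+=\rho^-$.

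Thus $p_x=-ap_t$ and $m_x=-am_t$ for some constant $a$. The equations become $(1-a)p_t=(1+a)m_t=\frac12\bar v^2$, which forces $|a|<1$. Then $\bar v_t=\bar v^2/(1-a^2)$ and $\bar v_x=-a\bar v_t$. Hence $1/\bar v$ is affine and vanishes at the origin. The function $m-p+a\bar v$ is constant, and it tends to $0$ as $t\to-\infty$. We conclude that
\[
\T_\infty=ax,\qquad p+m=\frac{1-a^2}{ax-t},\qquad m-p=-a(p+m).
\]
These are the $t$- and $x$-derivatives of $-(1-a^2)\log(ax-t)$.

Recall that $P+M=(ru)_t$ and $M-P=(ru)_r$. Also, $u(t_*-\ell,r_*)=O(|\log\ell|)$ by Lemma \ref{lem:scale}. For each $\omega\in\mathbb S^2$, it follows that along our sequence
\[
u(t_*+\ell t,r_*\omega+\ell x)-u(t_*-\ell,r_*\omega)\to u^{a\omega}(t,x)\qquad\text{in }C^\infty_{\rm loc}(\{t<a\omega\cdot x\}),
\]
where now $x\in\R^3$. Proposition \ref{prop:stab} applies for small $\ell$. This proves Proposition \ref{prop7}, and hence Theorem \ref{thm2}(i).

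\subsection{Planar solutions}

Let $L=\partial_t+\partial_1$, $\Lb=\partial_t-\partial_1$, $P=\frac12\Lb u$ and $M=\frac12Lu$. Then \eqref{rad} holds with the factor $r$ replaced by $1$, and $\mcl L(LW)=\mcl L(\Lb W)=0$. We repeat the proof with $\kappa=0$ and with $\partial_1$ in place of $S$; the terms that came from differentiating $1/r$ are absent. There is no center, so every maximal null segment in the graph of $\T$ would end at an exposed point. Hence every boundary point is exposed, and Theorem \ref{thm2}(ii) follows.\qed

\end{document}
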